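\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\def\R{\mathbb{R}}
\def\cH{\mathbf{H}}
\def\Ha{\mathcal{H}^{d-1}}
\def\cR{\mathcal{R}}
\def\cF{\mathcal{F}}
\def\cA{\mathcal{A}}
\def\loc{\mathrm{loc}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title[Weak solutions of the supercooled Stefan problem]{Almost everywhere regularity of the free boundary for all weak solutions of the supercooled Stefan problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a free boundary regularity theorem for arbitrary weak solutions of the supercooled Stefan problem in every dimension $d\geq2$. Such solutions can be very wild: the ice may be nowhere dense at all times, with an interface of positive volume. The existing theory applies only where the set of points that eventually freeze is open.

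We show that almost every point that freezes does so in one of two ways. Either the temperature is asymptotic to a planar front, which has finite nonzero speed and obeys the classical Stefan condition, or the supercooling equals the latent heat at the instant of freezing. Moreover, at almost every time, the harmonic measure of the liquid is equivalent to surface measure on a rectifiable set of points of the first kind. Thus a weak solution may leave a fractal behind, but it cannot advance as one.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The freezing of a liquid that has been cooled below its melting point is modeled by the supercooled Stefan problem
\begin{equation}\label{eq:stefan}
\eta_t-\Delta\eta=(\chi_{\{\eta>0\}})_t\leq0\quad\text{in }\Omega\times(0,T).
\end{equation}
Here $\Omega\subset\R^d$ is open, $d\geq2$, and $0<T\leq\infty$. The function $\eta\geq0$ is the amount of supercooling, the latent heat is one, and the inequality says that ice never melts. By a \emph{weak solution} we mean any non-negative $\eta\in L^1_\loc$ that satisfies \eqref{eq:stefan} in the sense of distributions. We impose no initial or boundary conditions.

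Every weak solution has a natural representative (Section \ref{ss:semiconvex}), for which $\{\eta>0\}$ is an open set of the form $\{t<s(x)\}$. We call $s:\Omega\to[0,T]$ the \emph{freezing time}, and we denote the liquid region and the \emph{transition zone} by
\[
D_t:=\{x\in\Omega:s(x)>t\},\qquad\Gamma:=\{x\in\Omega:0<s(x)<T\}.
\]

Problem \eqref{eq:stefan} is ill-posed. It is closely related to diffusion-limited aggregation (DLA) \cite{NSZ}, and a basic question is whether its fronts can be fractal. In one dimension there is a detailed theory of physical solutions \cite{DNS,Mun}. In higher dimensions, weak solutions were constructed in \cite{KK,CKK}, and the first regularity theory is due to Engelstein, Kim and Munoz \cite{EKM}. They prove that, near \emph{interior} points of $\Gamma$, the function $s$ is $C^1$ and the singular set is the critical set of $s$. They also bound the size of this set, in parallel with the theory of melting \cite{Caf77,FRS,Col}.

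Chu, Kim and Munoz \cite{CKM} show that $\Gamma$ is essentially open for the so-called maximal solutions. They also show that general weak solutions exhibit fractal freezing and waiting times. If $\Gamma$ is nowhere dense, the results of \cite{EKM} apply at no point. To our knowledge, it was not known whether such a solution satisfies the Stefan condition anywhere.

The goal of this paper is to remove every assumption on the transition zone. Recall that $s$ has \emph{approximate gradient} $\nabla s(x)$ at $x$ if $r^{-1}(s(x+ry)-s(x))\to\nabla s(x)\cdot y$ locally in measure as $r\downarrow0$. We let
\[
\cR:=\{x\in\Gamma:\nabla s(x)\text{ exists and is nonzero}\},\qquad\cR_t:=\cR\cap\{s=t\}.
\]
On $\cR$ we define the speed $V:=|\nabla s|^{-1}$ and the normal $\nu:=V\nabla s$.

\begin{thm}\label{thm:main}
Let $\eta$ be a weak solution to \eqref{eq:stefan}. Then $s$ is approximately differentiable at almost every point of $\Gamma$. At every $x\in\cR$,
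\begin{equation}\label{eq:wave}
\eta(x+y,s(x)+\tau)=V\,(y\cdot\nu-V\tau)_++o(|y|+|\tau|)\quad\text{as }(y,\tau)\to(0,0).
\end{equation}
At almost every $x\in\Gamma\setminus\cR$,
\begin{equation}\label{eq:jump}
\lim_{r\downarrow0}\eta(x+ry,s(x)+r^2\tau)=\chi_{\{\tau<0\}}\quad\text{locally uniformly in }\{\tau\neq0\}.
\end{equation}
\end{thm}

The error in \eqref{eq:wave} is uniform, with no exceptional set of $(y,\tau)$. The expansion says that the front has a tangent plane and that its speed equals the slope of the temperature, which is the classical Stefan condition. The second alternative does occur, for instance for $\eta=\chi_{\{t<t_0\}}$. It requires that $\eta(x,t)\to1$ as $t\uparrow s(x)$.

Our second result describes the entire interface at a typical time, including the parts that do not belong to $\Gamma$. We write $\omega^y_D$ for the harmonic measure of a bounded open set $D$ with pole at $y$.

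\begin{thm}\label{thm:harmonic}
Let $\eta$ be a weak solution to \eqref{eq:stefan}. For every $t$, the set $\cR_t$ is covered by countably many Lipschitz graphs. For almost every $t$,
\begin{equation}\label{eq:flux}
\Delta\eta(\cdot,t)=\eta_t(\cdot,t)\chi_{D_t}+V\,\Ha|_{\cR_t}\quad\text{as measures on }\Omega,
\end{equation}
and, for every ball $B\Subset\Omega$ and every Borel set $N\subset B\cap\partial D_t$,
\begin{equation}\label{eq:equiv}
\omega^y_{B\cap D_t}(N)=0\ \text{ for all }y\in B\cap D_t\quad\Longleftrightarrow\quad\Ha(N\cap\cR_t)=0.
\end{equation}
\end{thm}

In a general domain, harmonic measure can be singular with respect to $\Ha$, and for $d\geq3$ its dimension can exceed $d-1$ \cite{Mak,Wol}. Growth driven by such a measure is the mechanism behind the usual picture of DLA. Theorem \ref{thm:harmonic} excludes it for every weak solution. At almost every time, the purely unrectifiable part of the interface receives no heat, and harmonic-almost every interface point is a planar front with finite positive speed.

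When the supercooling stays below the latent heat, \eqref{eq:jump} is impossible. Theorem \ref{thm:main} and the coarea formula then give the following.

\begin{cor}\label{cor:sub}
Suppose that $\|\eta\|_{L^\infty(K)}<1$ for every compact $K\subset\Omega\times(0,T)$. Then \eqref{eq:wave} holds at almost every point of $\Gamma$, and for every Borel set $E\subset\Omega$ and all $0<t_1<t_2<T$,
\[
|E\cap\{t_1<s\leq t_2\}|=\int_{t_1}^{t_2}\int_{E\cap\cR_t}V\,d\Ha\,dt.
\]
In particular, the frozen volume is locally absolutely continuous in time.
\end{cor}

These are almost everywhere statements, and they do not replace the everywhere statements of \cite{EKM} when $\Gamma$ is open. For general weak solutions they cannot be upgraded in that direction. In Section \ref{sec:example} we give solutions with $\eta\leq\frac12$ for which $s$ is discontinuous at every point of $\Gamma$ and the interface has positive Lebesgue measure.

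We deduce both theorems from a result on the weighted obstacle problem
\begin{equation}\label{eq:obstacle}
\begin{cases}
w_t-\Delta w=-f(x)\chi_{\{w>0\}}&\text{in }\Omega\times(0,T),\\
w\geq0,\quad w_t\leq0,\quad\{w_t<0\}=\{w>0\}\text{ a.e.},
\end{cases}
\end{equation}
where $T<\infty$ and $0\leq f\in L^\infty_\loc(\Omega)$. Solutions belong to $W^{2,1}_{p,\loc}$ for all $p<\infty$, so $w$ and $\nabla w$ are continuous. In this setting $\eta:=-w_t$, and $s$ is defined by $\{w>0\}=\{t<s(x)\}$. We now require points of $\cR$ to be, in addition, Lebesgue points of $f$ at which $f>0$.

\begin{thm}\label{thm:weighted}
Let $w$ solve \eqref{eq:obstacle}. Then the conclusions of Theorems \ref{thm:main} and \ref{thm:harmonic} hold with $\Gamma\cap\{f>0\}$ in place of $\Gamma$, once the right-hand sides of \eqref{eq:wave} and \eqref{eq:jump}, and the last term of \eqref{eq:flux}, are multiplied by $f(x)$.
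\end{thm}

No regularity of $f$ is assumed. This should be compared with Blank's examples \cite{Bla}, where the free boundary of an obstacle problem with continuous right-hand side fails to have a tangent plane at a flat point. For the melting problem with rough data, a pointwise jump condition was obtained by Danielli and Korten \cite{DK} under an additional density assumption.

\subsection{Main ideas of the proofs}
Integrating \eqref{eq:stefan} in time gives \eqref{eq:obstacle}, with a weight that behaves like the indicator of an arbitrary measurable set. No pointwise theory is available for such weights. Our approach is to pass information back and forth between two measures.

The link is established in Section \ref{sec:apriori}. Away from the points where \eqref{eq:jump} holds, the measure $f\,dx$ on $\Gamma$ is the time integral of the heat fluxes $\lambda_t$ across the interface, and $\lambda_t$ has the same null sets as harmonic measure. This relies on the semiconvexity of $w$ in time, which we prove by adapting \cite{FRS,EKM}. Consequently, any property of Lebesgue-almost every point holds at harmonic-almost every point of almost every interface.

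The property we transfer is of Littlewood--Paley type, as in \cite{Dor}. The $L^1$ oscillation of $f$ at a typical point tends to zero with no rate. Its oscillation in $H^{-1}$, however, is \emph{square summable} over scales. The obstacle problem depends on its right-hand side in a Lipschitz way in exactly this norm. An improvement of flatness in the spirit of \cite{Mon} then shows that the distance from $w(\cdot,t)$ to the half-space solutions is square summable too.

Square summability does not give a tangent plane at a given point, since the normal may keep turning. We show that it does give one at harmonic-almost every point. The graph construction comes from quantitative rectifiability \cite{DS,DT}, and its use for harmonic measure is modeled on \cite{BJ,AAM}. In our setting the flatness is that of the solution, and not of the interface. Liquid inclusions may be dense in the ice, so the interface need not be close to a plane in Hausdorff distance at any scale.

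We then return to Lebesgue measure. Tangent planes make $s$ monotone along cones on countably many pieces of $\Gamma$, hence approximately differentiable. The absolute continuity of $\lambda_t$ and the coarea formula force $\nabla s\neq0$. Finally, semiconvexity turns this measure-theoretic information into the uniform expansion \eqref{eq:wave}.

\subsection{Outline of the paper}
Section \ref{sec:prelim} contains preliminary facts. Section \ref{sec:apriori} identifies the heat flux. In Section \ref{sec:blowup} we classify blow-ups on time slices and prove the square function estimate. Section \ref{sec:harmonic} studies the harmonic measure of the flat points. The main results are proved in Section \ref{sec:proofs}, and the examples are given in Section \ref{sec:example}.

\section{Preliminary facts}\label{sec:prelim}

\subsection*{Notation}
We write $\cH:=\Delta-\partial_t$ and $x=(x',x_d)$, and $B'_r$ denotes a ball in $\R^{d-1}$. For a function $u$ of the space variables, $u_{x,r}(y):=r^{-2}u(x+ry)$. A set is \emph{purely unrectifiable} if it meets every Lipschitz graph, over any hyperplane, in an $\Ha$-null set. In particular, $\Ha$-null sets are purely unrectifiable. We fix a Borel representative of $f$.

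\subsection{The obstacle problem}

\begin{lem}\label{lem:reduction}
Let $\eta$ be a weak solution to \eqref{eq:stefan}. For almost every $t_1\in(0,T)$, the function $w(x,t):=\int_t^{t_1}\eta(x,\tau)\,d\tau$ solves \eqref{eq:obstacle} in $\Omega\times(0,t_1)$, with a weight $f$ that equals one on $\{s<t_1\}$.
\end{lem}

\begin{proof}
The function $\chi_{\{\eta>0\}}$ is non-increasing in time, so it agrees a.e.\ with $\chi_{\{t<s(x)\}}$ for some measurable $s$. For $t<t_1$ the same is true of $\chi_{\{w>0\}}$. Since $\eta$ is non-negative and subcaloric, it is locally bounded. Integrating \eqref{eq:stefan} from $t$ to $t_1$ gives
\[
w_t-\Delta w=\chi_{\{t_1<s\}}-\chi_{\{t<s\}}-\eta(\cdot,t_1)=-f\chi_{\{t<s\}},\qquad f:=\chi_{\{s\leq t_1\}}+\eta(\cdot,t_1).\qedhere
\]
\end{proof}

We will use three classical facts; see \cite{Caf98,Wei,PSU}. First, by the Harnack inequality,
\begin{equation}\label{eq:growth}
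u\geq0,\ \ |\Delta u|\leq M\text{ in }B_{2r}(x),\ \ u(x)=0\quad\Longrightarrow\quad u\leq CMr^2\text{ in }B_r(x).
\end{equation}
Second, let $a>0$ be a constant and let $u\geq0$ solve $\Delta u=a\chi_{\{u>0\}}$. Then $u$ is nondegenerate: $\sup_{B_r(x)}u\geq ar^2/(2d)$ whenever $u(x)>0$. Third, for such $u$ the Weiss energy
\[
W_a(u,r):=r^{-d-2}\int_{B_r}(|\nabla u|^2+2au)-2r^{-d-3}\int_{\partial B_r}u^2
\]
is non-decreasing in $r$. It is constant on an interval only if $u$ is $2$-homogeneous on the corresponding annulus. The $2$-homogeneous solutions are
\begin{equation}\label{eq:homog}
0,\qquad\tfrac a2(y\cdot e)_+^2\ \text{ with }|e|=1,\qquad p\in\mathcal P_a,
\end{equation}
where $\mathcal P_a$ is the set of non-negative quadratic forms with $\Delta p=a$. Their energies are $0$, $\kappa a^2$ and $2\kappa a^2$, respectively, for some $\kappa=\kappa(d)>0$.

\subsection{Harmonic measure}
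For a bounded open set $D$, the measure $\omega_D^y$ is the law of the point where Brownian motion started at $y$ exits $D$. It vanishes on polar sets. For smooth $\phi$, the function $\bar\phi(y):=\int\phi\,d\omega^y_D$ is the harmonic function with $\phi-\bar\phi\in H^1_0(D)$.

We will use Dahlberg's theorem \cite{Dah}: if $U$ is a bounded Lipschitz domain, then $\omega_U^y$ and $\Ha|_{\partial U}$ have the same null sets. Moreover, if $Z\subset\partial U$, $\Ha(Z)\geq c$ and $\dist(y,\partial U)\geq c$, then $\omega_U^y(Z)\geq c'>0$, where $c'$ depends only on $c$, $d$ and the Lipschitz character of $U$.

\begin{lem}\label{lem:flux}
Let $D$ be bounded and open. Suppose that $v\in H_0^1(D)\cap L^\infty$ satisfies $-\Delta v=k$ in $D$, with $k\in L^1(D)\cap L^\infty_\loc(D)$. Extend $v$ and $k$ by zero, and set $\cF(v):=\Delta v+k$ in $\R^d$. Then
\[
\cF(v)=\int_Dk(y)\,\omega_D^y\,dy.
\]
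Moreover, $\cF(\zeta v)=\zeta\cF(v)$ for smooth $\zeta$, and $\cF(v)\geq0$ if $v\geq0$.
\end{lem}

\begin{proof}
Functions in $H^1_0(D)\cap L^\infty$ are valid test functions for the equation, being $H^1$ limits of uniformly bounded sequences in $C_c^\infty(D)$. Hence, for $\phi\in C_c^\infty(\R^d)$,
\[
\int\nabla v\cdot\nabla\phi=\int_D\nabla v\cdot\nabla(\phi-\bar\phi)=\int_Dk(\phi-\bar\phi),
\]
which is the formula. The second claim is the product rule. If $v,\phi\geq0$, we test with $\phi\min(v/\varepsilon,1)$ and let $\varepsilon\downarrow0$. This gives $\int\nabla v\cdot\nabla\phi\leq\int_{\{v>0\}}k\phi=\int k\phi$, because $k=0$ a.e.\ on $\{v=0\}$.
\end{proof}

\section{A priori estimates and the heat flux}\label{sec:apriori}

From now on, $w$ is a solution to \eqref{eq:obstacle}. Let $\sigma$ be the image of Lebesgue measure on $\Gamma$ under the map $x\mapsto(x,s(x))$. Differentiating \eqref{eq:obstacle} in time gives
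\begin{equation}\label{eq:Heta}
\cH\eta=f\sigma\geq0.
\end{equation}
Thus $\eta$ is locally bounded and, by Caccioppoli's inequality, $\nabla\eta\in L^2_\loc$.

\subsection{Semiconvexity in time}\label{ss:semiconvex}
The proofs of \cite[Prop.~3.4]{FRS} and \cite[Prop.~3.4]{EKM} use the continuity of $\eta$ and of $s$, respectively. Neither is available here, so we use second differences of $w$.

\begin{prop}\label{prop:semiconvex}
Locally in $\Omega\times(0,T)$, one has $w_{tt}\geq-C$.
\end{prop}

\begin{proof}
Let $v_h(x,t):=h^{-2}(w(x,t+h)-2w(x,t)+w(x,t-h))$. This function is continuous, non-negative on $\{w=0\}$, and supercaloric in $\{w>0\}$. Hence its negative part $v_h^-$ is subcaloric.

We can write $v_h=-\partial_t\eta_h$, where $\eta_h$ is the convolution of $\eta$ in time with the kernel $h^{-2}(h-|t|)_+$. By \eqref{eq:Heta}, the functions $\eta_h$ and $\cH\eta_h$ are bounded in $L^1_\loc$, uniformly in $h$. The weak-type parabolic Calder\'on--Zygmund estimate \cite[Thm.~3.5]{FRS} bounds $v_h$ locally in weak $L^1$, and therefore in $L^{1/2}_\loc$. The local maximum principle for subsolutions gives $v_h^-\leq C$. Now let $h\downarrow0$.
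\end{proof}

Since $w$ is continuous, $w(x,\cdot)$ is locally semiconvex for \emph{every} $x$. We fix the representative $\eta:=-\partial_t^+w$, which is right-continuous in time and vanishes on $\{w=0\}$. In the open set $\{w>0\}$ it is caloric, and hence positive by the strong maximum principle. In Lemma \ref{lem:reduction}, changing $t_1$ only adds a function of $x$ to $w$. So this also defines the representative of a weak solution used in the introduction.

By right-continuity, for every $t\in(0,T)$,
\begin{equation}\label{eq:slice}
\Delta w(\cdot,t)=(f-\eta(\cdot,t))\chi_{D_t}.
\end{equation}

\subsection{The temperature at the instant of freezing}
Locally, $t\mapsto\eta(x,t)-Ct$ is bounded and non-increasing. Therefore the limit
\[
m(x):=\lim_{t\uparrow s(x)}\eta(x,t),\qquad x\in\Gamma,
\]
exists, and the function $g:=\eta_t\chi_{\{w>0\}}$ is in $L^1_\loc$. In the sense of distributions, $\eta_t=g-m\sigma$. Thus \eqref{eq:Heta} becomes
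\begin{equation}\label{eq:Deta}
\Delta\eta=g+(f-m)\sigma.
\end{equation}

\begin{lem}\label{lem:m}
One has $m(f-m)=0$ a.e.\ on $\Gamma$.
\end{lem}

\begin{proof}
Let $\psi_h(x,t):=h^{-1}(w(x,t-h)-2w(x,t)+w(x,t+h))$, which is the difference between the backward and forward time averages of $\eta$. Both $\psi_h$ and $\nabla\psi_h$ are continuous, and $\psi_h$ is locally bounded uniformly in $h$. As $h\downarrow0$, we have $\psi_h\to0$ pointwise in $\{w>0\}$, and $\psi_h,\nabla\psi_h\to0$ in $L^2_\loc$. On the other hand, for $x\in\Gamma$,
\[
\psi_h(x,s(x))=h^{-1}w(x,s(x)-h)\to m(x).
\]
Testing \eqref{eq:Deta} with $\zeta\psi_h$, where $\zeta\in C_c^\infty$, and letting $h\downarrow0$, we get $\int\zeta\,m(f-m)\,d\sigma=0$.
\end{proof}

Up to a null set, $\Gamma\cap\{f>0\}$ is therefore the disjoint union of
\[
\Gamma_0:=\{x\in\Gamma:m=0<f\}\quad\text{and}\quad\Gamma_1:=\{x\in\Gamma:m=f>0\},
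\]
and $\Delta\eta-g=f\chi_{\Gamma_0}\sigma$.

\subsection{Time slices}
For almost every $t$ we have $\eta(\cdot,t)\in H^1_\loc$ and $g(\cdot,t)\in L^1_\loc$. We define the \emph{heat flux}
\[
\lambda_t:=\Delta\eta(\cdot,t)-g(\cdot,t).
\]
Testing with a countable dense family of non-negative functions, we see that $\lambda_t$ is a non-negative Radon measure for almost every $t$, and that $f\chi_{\Gamma_0}\sigma=\lambda_t\,dt$. In particular, $\lambda_t$ is concentrated on $\Gamma_0\cap\{s=t\}$ for almost every $t$, and
\begin{equation}\label{eq:disint}
\int_Af\,dx=\int_0^T\lambda_t(A)\,dt\qquad\text{for Borel sets }A\subset\Gamma_0.
\end{equation}
Every level set of $s$ in $\Gamma_0$ is therefore Lebesgue-null.

We call $t$ a \emph{good time} if the above properties of $\lambda_t$ hold and $h^{-1}(w(\cdot,t)-w(\cdot,t+h))\to\eta(\cdot,t)$ in $H^1_\loc$ as $h\downarrow0$. Almost every time is good. These difference quotients are continuous and vanish outside $D_t$. Hence, at a good time,
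\begin{equation}\label{eq:H10}
\zeta\eta(\cdot,t)\in H^1_0(B\cap D_t)\qquad\text{for all balls }B\Subset\Omega\text{ and all }\zeta\in C_c^\infty(B).
\end{equation}

\begin{prop}[Heat flux and harmonic measure]\label{prop:equiv}
Let $t$ be a good time, let $B\Subset\Omega$ be a ball, and let $D:=B\cap D_t$. A Borel set $N\subset B$ satisfies $\lambda_t(N)=0$ if and only if $\omega_D^y(N)=0$ for all $y\in D$.
\end{prop}

\begin{proof}
We may assume that $N$ is compact. Let $q(y):=\omega^y_D(N)$, and take $0\leq\zeta\in C_c^\infty(B)$ with $\zeta=1$ on $N$. By \eqref{eq:H10}, Lemma \ref{lem:flux} applies to $\zeta\eta(\cdot,t)$, and $\cF(\zeta\eta(\cdot,t))=\zeta\lambda_t$. Thus $q\equiv0$ implies $\lambda_t(N)=0$.

Conversely, suppose that $q>0$ in a component $D^*$ of $D$. Fix a ball $B^*\Subset D^*$ and a number $\tau_0\in(0,t)$. Let $P_\tau$ be the Dirichlet heat semigroup of $D$, and set
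\[
\Phi(\cdot,\tau):=\int_0^\tau P_{\tau'}\chi_{B^*}\,d\tau',\qquad\phi:=\Phi(\cdot,\tau_0)\in H^1_0(D)\cap L^\infty.
\]
Then $-\Delta\phi=\chi_{B^*}-P_{\tau_0}\chi_{B^*}$ in $D$. By Lemma \ref{lem:flux} and the symmetry of $P_{\tau_0}$,
\[
\cF(\phi)(N)=\int_{B^*}(q-P_{\tau_0}q).
\]
The function $q-P_\tau q$ is the probability of exiting $D$ through $N$ by time $\tau$, so it is non-negative and caloric. If it vanished at a point of $D^*\times\{\tau_0\}$, the strong maximum principle would give $q=P_{\tau_0}q$ in $D^*$. Then $q=P_{n\tau_0}q\to0$ in $D^*$, which is false. Hence $\cF(\phi)(N)>0$.

The function $\eta$ is caloric and positive in $D\times[t-\tau_0,t]$, and it is bounded away from zero on $\overline{B^*}\times[t-\tau_0,t]$. The function $\Phi$ is bounded, is caloric outside $\overline{B^*}$, and has zero initial and lateral data. By comparison, first on smooth subdomains exhausting $D$, we obtain $\eta(\cdot,t)\geq c\phi$ for some $c>0$. Applying Lemma \ref{lem:flux} to $\zeta(\eta(\cdot,t)-c\phi)\geq0$ gives $\lambda_t(N)\geq c\,\cF(\phi)(N)>0$.
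\end{proof}

\section{Blow-up analysis on time slices}\label{sec:blowup}

By \eqref{eq:slice}, for every $t$ the pair $u=w(\cdot,t)$, $F=f-\eta(\cdot,t)$ satisfies
\begin{equation}\label{eq:elliptic}
u\geq0,\qquad\Delta u=F\chi_{\{u>0\}},\qquad F\in L^\infty_\loc,\qquad F\geq0\ \text{ a.e.\ on }\{u=0\}.
\end{equation}
For $x\in\Gamma$ we write $u^x:=w(\cdot,s(x))$. Thus $u^x(x)=0$ and $\{u^x>0\}=\{s>s(x)\}$.

\subsection{A square function for the right-hand side}
Let $\|F\|_{H^{-1}(B)}$ be the supremum of $\int F\phi$ over $\phi\in H_0^1(B)$ with $\|\nabla\phi\|_{L^2}\leq1$. We define
\[
\alpha_F(x,r):=\min_{a\in\R}r^{-1-d/2}\|F-a\|_{H^{-1}(B_r(x))}.
\]
This quantity is scale invariant and subadditive in $F$.

\begin{lem}\label{lem:LP}
If $F\in L^2(\R^d)$, then $\int_0^1\alpha_F(x,r)^2\frac{dr}r<\infty$ for almost every $x$. If $F\in H^1(\R^d)$, this holds for all $x$ outside a polar set.
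\end{lem}

\begin{proof}
Let $F_r$ be the mollification of $F$ at scale $r$ by a smooth, even, compactly supported kernel. Write $F-F_r=\operatorname{div}X_r$, where $X_r:=\nabla\Delta^{-1}(F-F_r)$. By the Poincar\'e inequality,
\[
\alpha_F(x,r)^2\leq C\fint_{B_r(x)}\big(r^{-2}|X_r|^2+r^2|\nabla F_r|^2\big).
\]
Plancherel's theorem then gives
\[
\int_{\R^d}\int_0^\infty\alpha_F(x,r)^2\,\frac{dr}r\,dx\leq C\int_{\R^d}|\hat F(\xi)|^2\int_0^\infty\min\Big(r|\xi|,\frac1{r|\xi|}\Big)^2\frac{dr}r\,d\xi\leq C\|F\|_{L^2}^2.
\]

If $F\in H^1$, the Poincar\'e inequality gives $\alpha_F(x,r)^2\leq Cr^{2-d}\int_{B_r(x)}|\nabla F|^2$. The square function is then bounded by the truncated Newtonian potential of $C|\nabla F|^2\in L^1$ (the logarithmic potential if $d=2$). This potential is finite outside a polar set.
\end{proof}

\begin{defn}
Let $(u,F)$ satisfy \eqref{eq:elliptic}. A zero $x$ of $u$ is \emph{admissible} if there is a number $a=a(x)>0$ such that
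\[
\lim_{r\downarrow0}\fint_{B_r(x)}|F-a|=0,\qquad\text{and}\qquad\int_0^{r_1}\alpha_F(x,r)^2\,\frac{dr}r<\infty\quad\text{for some }r_1>0.
\]
\end{defn}

\begin{prop}\label{prop:admissible}
Almost every $x\in\Gamma_0$ is admissible for $u^x$, with $a(x)=f(x)$.
\end{prop}

\begin{proof}
By \eqref{eq:disint}, it suffices to check this at $\lambda_t$-almost every $x$, for almost every $t$. By Lemma \ref{lem:LP} and the Lebesgue differentiation theorem, the function $f$ satisfies both conditions, with $a=f(x)$, outside a Lebesgue-null set. That set is $\lambda_t$-null for almost every $t$.

Let $t$ be a good time. The square function of $\eta(\cdot,t)$ is finite outside a polar set, by Lemma \ref{lem:LP}. By \eqref{eq:H10}, the precise representative of $\eta(\cdot,t)$ vanishes on $\Omega\setminus D_t$ outside a polar set \cite[Chs.~6 and 9]{AH}. At such points $\fint_{B_r(x)}\eta(\cdot,t)\to0$. Polar sets are $\lambda_t$-null by Proposition \ref{prop:equiv}.
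\end{proof}

\subsection{Classification of blow-ups}
Let $x$ be admissible, and let $a=a(x)$. By \eqref{eq:growth}, the family $u_{x,r}$ is precompact in $C^1_\loc$ as $r\downarrow0$. Any limit $u_0$ is non-negative, belongs to $W^{2,p}_\loc$, and satisfies $\Delta u_0=a$ in $\{u_0>0\}$. Hence $\Delta u_0=a\chi_{\{u_0>0\}}$. Since the Laplacians converge weakly, so do the indicators of the positivity sets. As the limit is again an indicator,
\begin{equation}\label{eq:indicators}
\chi_{\{u_{x,r}>0\}}\to\chi_{\{u_0>0\}}\quad\text{in }L^1_\loc
\end{equation}
along the same sequence.

\begin{lem}\label{lem:types}
At an admissible point, all blow-up limits belong to the same one of the three classes in \eqref{eq:homog}.
\end{lem}

\begin{proof}
Translate $x$ to the origin, and consider the bounded sequence $W_j:=W_a(u,2^{-j})$. Suppose that it does not converge. Choose $c\notin\{0,\kappa a^2,2\kappa a^2\}$ strictly between its lower and upper limits. Then $W_j\leq c\leq W_{j+1}$ for infinitely many $j$.

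Along these scales we obtain a blow-up with $W_a(u_0,1)\leq c\leq W_a(u_0,\frac12)$. By monotonicity, $W_a(u_0,\cdot)\equiv c$ on $[\frac12,1]$, so $u_0$ agrees on $B_1\setminus B_{1/2}$ with a $2$-homogeneous solution $\tilde u_0$. On $[\frac12,1]$, the difference $W_a(u_0,r)-W_a(\tilde u_0,r)$ is both constant and a multiple of $r^{-d-2}$, so it vanishes. Thus $c$ is the energy of $\tilde u_0$, a contradiction.

Therefore $W_j$ converges. Every blow-up along dyadic scales then has constant energy $\lim W_j$, and so is homogeneous. Every other blow-up is a rescaling of one of these.
\end{proof}

We call an admissible point \emph{flat} if its blow-ups are half-space solutions $\frac a2(y\cdot e)_+^2$. At this stage, $e$ may depend on the sequence of scales.

\begin{prop}\label{prop:flat}
Almost every $x\in\Gamma_0$ is a flat point of $u^x$.
\end{prop}

\begin{proof}
Suppose first that the blow-ups vanish on a set $A\subset\Gamma_0$ of positive measure. By \eqref{eq:indicators} and Egorov's theorem, we may assume that
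\[
|\{s>s(y)\}\cap B_r(y)|=o(r^d)\quad\text{uniformly in }y\in A.
\]
Let $x$ be a density point of $A$. The level sets of $s$ in $A$ are null. So, for small $r$, there is $y\in A\cap B_r(x)$ such that $s>s(y)$ on at least half of $A\cap B_r(x)$. This contradicts the last display at radius $2r$.

Suppose next that the blow-ups are quadratic forms on a set $A\subset\Gamma_0$ of positive measure. By the theorems of Egorov and Lusin, we may assume that $f|_A$ is continuous, and that the distance in $L^\infty(B_2)$ from $(u^y)_{y,r}$ to $\mathcal P_{f(y)}$ tends to zero uniformly in $y\in A$. Let $x\in A$ be a density point, and let $(u^x)_{x,r_n}\to p$. Choose $z\in B_1$ with $p(z)>0$, and points $y_n\in A$ with $(y_n-x)/r_n\to z$.

For large $n$ we have $u^x(y_n)>0$. Hence $s(y_n)>s(x)$, and so $u^{y_n}\leq u^x$. Along a subsequence, $(u^{y_n})_{y_n,r_n}\to\tilde p\in\mathcal P_{f(x)}$ in $B_2$, and
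\[
0\leq\tilde p(\cdot-z)\leq p\quad\text{in }B_1.
\]
The function $p-\tilde p(\cdot-z)$ is harmonic, is non-negative in $B_1$, and vanishes at the origin. It therefore vanishes identically, which gives $p(z)=0$. This is a contradiction.
\end{proof}

\subsection{Square summability of the flatness}
We define
\[
\beta(x,r):=\inf\big\{r^{-2-d/2}\|u-\tfrac12\ell_+^2\|_{L^2(B_r(x))}:\ell\text{ affine}\big\}.
\]
Directly from the definitions, if $\gamma$ denotes either $\beta$ or $\alpha_F$, then $\gamma(x,r')\leq(r/r')^{2+d/2}\gamma(x,r)$ for $r'\leq r$. We may therefore pass freely between integrals in $dr/r$ and sums over geometric sequences of radii.

\begin{lem}\label{lem:affine}
Let $\ell$ and $\tilde\ell$ be affine, with $\tilde\ell\geq\frac18$ on some ball of radius $\frac14$ contained in $B_1$. If $\varepsilon:=\|\ell_+^2-\tilde\ell_+^2\|_{L^2(B_1)}$ is smaller than a dimensional constant, then $|\ell-\tilde\ell|\leq C\varepsilon$ in $B_1$.
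\end{lem}

\begin{proof}
On the given ball, $|\ell_+-\tilde\ell|\leq8|\ell_+^2-\tilde\ell^2|$. By Chebyshev's inequality, this is at most $C\varepsilon<\frac18$ on half of that ball, and there $\ell_+=\ell$. An affine function that is bounded by $C\varepsilon$ on such a set is bounded by $C'\varepsilon$ in $B_1$.
\end{proof}

In particular, when $u_{x,r}$ is close to a half-space solution, the infimum defining $\beta(x,r)$ is attained. We denote a minimizer by $\ell_{x,r}$.

\begin{prop}\label{prop:beta}
At every flat point $x$, one has $\int_0^{r_1}\beta(x,r)^2\frac{dr}r<\infty$ for some $r_1>0$.
\end{prop}

\begin{proof}
We may assume that $x=0$ and $a(x)=1$, and we omit $x$ from the notation. We claim that, for a small dimensional constant $\theta$, there is $K<\infty$ such that
\begin{equation}\label{eq:decay}
\beta(\theta r)\leq\tfrac12\beta(r)+K\alpha_F(r)\quad\text{for all small }r.
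\end{equation}
Squaring \eqref{eq:decay} and summing over the radii $\theta^jr_1$ then proves the proposition.

If the claim fails, there are $r_n\downarrow0$ with $\beta(\theta r_n)>\frac12\beta(r_n)+n\alpha_F(r_n)$. Then $\beta_n:=\beta(r_n)>0$ and $\alpha_n:=\alpha_F(r_n)=o(\beta_n)$. Let $u_n$, $F_n$ and $\ell_n$ be the rescalings of $u$, $F$ and $\ell_{0,r_n}$ to $B_1$. After a rotation and along a subsequence, $u_n\to\frac12(y_d)_+^2$, $\ell_n\to y_d$ and $\beta_n\to0$. Let $a_n$ satisfy $\|F_n-a_n\|_{H^{-1}(B_1)}=\alpha_n$. Then $a_n\to1$.

\emph{Step 1: Replacing $F_n$ by a constant.} Let $\bar u_n\geq0$ solve $\Delta\bar u_n=a_n\chi_{\{\bar u_n>0\}}$ in $B_1$, with $\bar u_n=u_n$ on $\partial B_1$. By the sign condition in \eqref{eq:elliptic},
\[
\int_{B_1}\nabla u_n\cdot\nabla(\bar u_n-u_n)+F_n(\bar u_n-u_n)=\int_{\{u_n=0\}}F_n\bar u_n\geq0.
\]
The same inequality holds with the two solutions exchanged and with $a_n$ in place of $F_n$. Adding the two gives
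\begin{equation}\label{eq:stability}
\|\nabla(u_n-\bar u_n)\|_{L^2(B_1)}\leq\alpha_n=o(\beta_n).
\end{equation}

For large $n$ we have $\Delta(u_n-\frac12\ell_n^2)=F_n-|\nabla\ell_n|^2$ in $B_{1/4}(e_d/2)$. Testing with a fixed bump function gives $|a_n-|\nabla\ell_n|^2|\leq C\beta_n$. Multiplying $\ell_n$ by a factor $1+O(\beta_n)$, we obtain an affine function $\bar\ell_n$ with $|\nabla\bar\ell_n|^2=a_n$ such that
\[
v_n:=\beta_n^{-1}\big(\bar u_n-\tfrac12(\bar\ell_n)_+^2\big)\quad\text{satisfies}\quad\|v_n\|_{L^2(B_1)}\leq C(d).
\]

\emph{Step 2: Linearization.} The functions $\bar u_n$ and $\frac12(\bar\ell_n)_+^2$ solve the same obstacle problem, so $v_n\Delta v_n\geq0$. By Caccioppoli's inequality, a subsequence of $v_n$ converges in $L^2(B_{1/2})$ to some $v\in H^1(B_{1/2})$.

Since $\bar u_n\to\frac12(y_d)_+^2$ locally uniformly, $v$ is harmonic in $\{y_d>0\}$. By nondegeneracy, $v$ vanishes in $\{y_d<0\}$. Odd reflection shows that
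\[
|v(y)-(y_d)_+L(y')|\leq C(d)|y|^3\quad\text{in }B_{1/4}
\]
for some affine function $L$. Moreover,
\[
\beta_n^{-1}\Big(\tfrac12(\bar\ell_n+\beta_nL)_+^2-\tfrac12(\bar\ell_n)_+^2\Big)\to(y_d)_+L\quad\text{uniformly in }B_1.
\]
We use $\bar\ell_n+\beta_nL$ as a competitor at scale $\theta$. By \eqref{eq:stability}, we get $\limsup_n\beta(\theta r_n)/\beta_n\leq C(d)\theta$. This is a contradiction if $C(d)\theta<\frac12$.
\end{proof}

\section{The harmonic measure of the flat points}\label{sec:harmonic}

This section is devoted to the following result.

\begin{prop}\label{prop:unrect}
Let $u$ satisfy \eqref{eq:elliptic} in $\Omega$, let $B\Subset\Omega$ be a ball, and let $D:=B\cap\{u>0\}$. If $N\subset B$ is a purely unrectifiable Borel set of flat points, then $\omega^y_D(N)=0$ for all $y\in D$.
\end{prop}

\subsection{Reduction to uniformly flat sets}
Fix a small constant $\delta=\delta(d)>0$. In this section, $C$ and $c$ denote dimensional constants that are independent of $\delta$. By \eqref{eq:indicators} and Proposition \ref{prop:beta}, the flat points are covered by countably many closed sets, on each of which the following holds after multiplying $u$ by a constant. There is $r_0>0$ such that, for every point $x$ of the set,
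\begin{equation}\label{eq:small}
\int_0^{r_0}\beta(x,r)^2\,\frac{dr}r\leq\delta^2,
\end{equation}
and for every $r\leq r_0$ there is a unit vector $e=e(x,r)$ with
\begin{equation}\label{eq:close}
\|u_{x,r}-\tfrac12(y\cdot e)_+^2\|_{L^2(B_1)}\leq\delta,\qquad|B_1\cap\{y\cdot e<0\}\cap\{u_{x,r}>0\}|\leq\delta.
\end{equation}
By countable additivity and inner regularity, we may assume that $N$ is compact, that these conditions hold on $N$, and that $\dist(N,\partial B)>r_0$.

For $x\in N$ and $r\leq r_0$, we have $\beta(x,r)\leq\delta$, and Lemma \ref{lem:affine} gives
\begin{equation}\label{eq:ell}
|\ell_{x,r}(y)-(y-x)\cdot e(x,r)|\leq C\delta r\quad\text{for }y\in B_r(x).
\end{equation}
Suppose also that $\tilde x\in N$, $B_{\tilde r}(\tilde x)\subset B_r(x)$ and $\tilde r\geq r/100$. On the smaller ball, $\ell_{\tilde x,\tilde r}$ approximates $u$ at least as well as $\ell_{x,r}$ does. So Lemma \ref{lem:affine} also gives
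\begin{equation}\label{eq:coherent}
|\ell_{x,r}-\ell_{\tilde x,\tilde r}|\leq Cr\beta(x,r)\quad\text{in }B_r(x).
\end{equation}

Let $y\notin N$ and $\rho:=\dist(y,N)$. We say that $y$ is \emph{exposed} if $\rho\leq r_0/20$ and
\[
\ell_{x,r}(y)\leq\rho/4\quad\text{for some nearest point }x\in N\text{ and some }r\in[\rho,10\rho].
\]
In that case, \eqref{eq:ell} and \eqref{eq:coherent} give $(y-x)\cdot e(x,2r)\leq\rho/3$. Since $B_{\rho/2}(y)\subset B_{2r}(x)$, the second part of \eqref{eq:close} shows that
\begin{equation}\label{eq:exposed}
|\{u=0\}\cap B_{\rho/2}(y)|\geq c_0|B_{\rho/2}|\quad\text{for exposed }y,
\end{equation}
where $c_0=c_0(d)>0$.

\subsection{A Lipschitz graph}

\begin{lem}\label{lem:graph}
Suppose that $0\in N$, that $r_0\geq100$, and that $\nabla\ell_{0,1}$ is a positive multiple of $e_d$. Then there are a $2$-Lipschitz function $\tilde\varphi:\R^{d-1}\to[-\frac1{100},\frac1{100}]$ and a Borel set $E\subset B'_{1/10}$, with $|E|\geq\frac12|B'_{1/10}|$, such that:
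\begin{itemize}
\item[(a)] $x_d\leq\tilde\varphi(x')$ for all $x\in N\cap B_1$;
\item[(b)] for $z\in E$, the point $(z,\tilde\varphi(z))$ either belongs to $N$ or is exposed.
\end{itemize}
\end{lem}

\begin{proof}
For $j\geq0$ write $\rho_j:=10^{-j}$, $\ell_{x,j}:=\ell_{x,\rho_j}$ and $\beta_j(x):=\beta(x,30\rho_j)$. By \eqref{eq:small}, $\sum_j\beta_j(x)^2\leq C\delta^2$ for $x\in N$.

\emph{Step 1: The stopping time.} For $x\in N\cap B_1$, let $j(x)$ be the first index with $|\nabla\ell_{x,j}-e_d|>\frac1{100}$, and let $j(x)=\infty$ if there is none. By \eqref{eq:ell} and \eqref{eq:coherent}, $j(x)\geq1$. Let $N_j:=\{x\in N\cap B_1:j(x)\geq j\}$, and let $N_j'$ be its projection to $\R^{d-1}$.

If $x\in N_j$, then $|\nabla\ell_{x,i}-e_d|\leq\frac1{50}$ for all $i\leq j$, by \eqref{eq:coherent}. Thus $\{\ell_{x,j}=0\}$ is the graph of an affine function $A_{x,j}$, and
\begin{equation}\label{eq:A}
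|\nabla A_{x,j}|\leq\tfrac1{40},\qquad|A_{x,j}(x')-x_d|\leq C\delta\rho_j.
\end{equation}

We claim that if $x,y\in N_j$ and $|x'-y'|\leq10\rho_j$, then $|x-y|\leq20\rho_j$. Otherwise $2\rho_i<|x-y|\leq20\rho_i$ for some $i<j$. By \eqref{eq:ell} and \eqref{eq:coherent}, both $|\ell_{x,i}(x)|$ and $|\ell_{x,i}(y)|$ are at most $C\delta\rho_i$. Hence $|x_d-y_d|\leq(\frac1{50}+C\delta)|x-y|$. This gives $|x'-y'|\geq\frac12|x-y|>10\rho_j$, a contradiction.

For such $x$ and $y$, \eqref{eq:coherent} now yields
\begin{equation}\label{eq:Acoherent}
|A_{x,j}-A_{y,j}|+|A_{x,j}-A_{x,j-1}|\leq C\rho_j\beta_j(x)\quad\text{in }B'_{10\rho_j}(x'),
\end{equation}
where the second term is omitted if $j=0$.

\emph{Step 2: Construction of the graph.} Let $\cA_0:=A_{0,0}$, which is a constant of size $O(\delta)$. For $j\geq1$, choose points $y\in N_j$ whose projections form a maximal $\rho_j$-separated subset of $N_j'$. Patch the functions $A_{y,j}$ together, using a standard partition of unity subordinate to the balls $B'_{6\rho_j}(y')$. This gives a smooth function $\cA_j$ on the $4\rho_j$-neighborhood of $N_j'$. By \eqref{eq:Acoherent}, for all $j\geq0$ and \emph{every} $x\in N_j$,
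\begin{equation}\label{eq:patch}
|\nabla^i(\cA_j-A_{x,j})|\leq C\rho_j^{1-i}\beta_j(x)\quad\text{in }B'_{4\rho_j}(x'),\qquad i=0,1,2.
\end{equation}

Let $\psi_j$ be a cutoff that equals one on the $2\rho_j$-neighborhood of $N_j'$, is supported in its $3\rho_j$-neighborhood, and satisfies $|\nabla^i\psi_j|\leq C\rho_j^{-i}$ for $i\leq2$. For $j\geq1$ we define
\[
\xi_j:=\psi_j(\cA_j-\cA_{j-1}),\qquad\varphi_j:=\cA_0+\sum_{i=1}^j\xi_i,\qquad b_j:=\sum_{i=0}^2\rho_j^{i-1}|\nabla^i\xi_j|.
\]
The sets $N_j$ decrease, so $\psi_i=1$ near $\supp\psi_j$ for $1\leq i<j$. Hence $\varphi_j=\cA_{j-1}+\xi_j$ near $\supp\psi_j$, and $\varphi_j=\cA_j$ where $\psi_j=1$.

If $z\in\supp\psi_J$, choose $x\in N_J$ with $|z-x'|<4\rho_J$. This one point can be used in \eqref{eq:Acoherent} and \eqref{eq:patch} for all $j\leq J$, which gives $b_j(z)\leq C(\beta_j(x)+\beta_{j-1}(x))$. Therefore
\begin{equation}\label{eq:b}
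\sum_jb_j^2\leq C\delta^2\chi_{B_2'}.
\end{equation}

It follows that $\varphi_j$ converges uniformly to a function $\varphi$ with $|\varphi|\leq C\delta$. At a given point $z$, consider the last index $i\leq j$ with $z\in\supp\psi_i$. Then \eqref{eq:A}, \eqref{eq:patch} and \eqref{eq:b} give $|\nabla\varphi_j(z)|\leq\frac1{40}+C\delta$. If there is no such index, $\nabla\varphi_j(z)=0$. So $\varphi$ is $1$-Lipschitz. Also, by \eqref{eq:patch} and \eqref{eq:b},
\begin{equation}\label{eq:phiA}
|\varphi-A_{x,j}|\leq C\delta\rho_j\quad\text{in }B'_{2\rho_j}(x'),\qquad\text{for all }x\in N_j.
\end{equation}

\emph{Step 3: The stopped region is small.} For $i\leq j$, an integration by parts gives
\[
\Big|\int\nabla\xi_i\cdot\nabla\xi_j\Big|=\Big|\int\xi_j\Delta\xi_i\Big|\leq C10^{i-j}\int b_ib_j.
\]
Summing over $i$ and $j$ and using \eqref{eq:b}, we obtain $\int|\nabla\varphi|^2\leq C\delta^2$.

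Suppose that $j=j(x)<\infty$. Since $||\nabla\ell_{x,j}|-1|\leq C\delta$, the stopping condition gives $|\nabla A_{x,j}|\geq\frac1{200}$. By \eqref{eq:phiA} and the divergence theorem, the average of $\nabla\varphi$ over $B'_{\rho_j}(x')$ is $\nabla A_{x,j}+O(\delta)$. So the average of $|\nabla\varphi|^2$ over this ball is at least $c$. By the Vitali covering lemma, the open set
\[
O:=\bigcup_{j(x)<\infty}B'_{\rho_{j(x)}}(x')\qquad\text{satisfies}\qquad|O|\leq C\delta^2.
\]

\emph{Step 4: Conclusion.} Let $\tilde\varphi:=\varphi+\dist(\cdot,\R^{d-1}\setminus O)$ and $E:=B'_{1/10}\setminus O$. The bounds on $\tilde\varphi$ and $|E|$ hold if $\delta$ is small.

Let $x\in N\cap B_1$. If $j(x)=\infty$, then $x_d=\varphi(x')$ by \eqref{eq:A} and \eqref{eq:phiA}. Otherwise $x_d\leq\varphi(x')+C\delta\rho_{j(x)}\leq\tilde\varphi(x')$. This proves (a).

For (b), let $z\in E$ and suppose that $y:=(z,\varphi(z))\notin N$. Let $x\in N$ be a nearest point to $y$, and let $\rho:=|y-x|$. Then $\rho\leq|y|\leq\frac15$, so $x\in B_1$. Choose $j$ with $\rho_{j+1}<\rho\leq\rho_j$. If $j(x)<j$, then $z\in O$, which is false. Thus $x\in N_j$, and \eqref{eq:phiA} gives $|\ell_{x,j}(y)|\leq C\delta\rho_j\leq\rho/4$. Hence $y$ is exposed.
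\end{proof}

\subsection{Proof of Proposition \ref{prop:unrect}}
For $y\in\R^d$, let $q(y)$ be the probability that Brownian motion started at $y$ first enters the closed set $\R^d\setminus D$ at a point of $N$. Thus $q(y)=\omega^y_D(N)$ in $D$, and $q=0$ outside $D\cup N$. Let $M:=\sup_{\R^d\setminus N}q$. By the strong Markov property, for every bounded open set $U$ disjoint from $N$,
\begin{equation}\label{eq:markov}
q(y)\leq\int q\,d\omega_U^y,\qquad y\in U.
\end{equation}
We apply this to the balls centered at $y$ with radius less than $\frac12\dist(y,N)$. Together with \eqref{eq:exposed}, it gives
\begin{equation}\label{eq:gain}
q(y)\leq(1-c_0)M\quad\text{for exposed }y.
\end{equation}

Now let $y$ be a point that is not exposed, with $0<\rho:=\dist(y,N)\leq r_0/1000$. Translate a nearest point of $N$ to the origin, and rescale so that $\rho=\frac1{10}$. After a rotation, the hypotheses of Lemma \ref{lem:graph} hold. Since $y$ is not exposed, $\ell_{0,1}(y)>\frac1{40}$, and so $y_d\geq\frac1{50}$. Consider
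\[
U:=\{x:|x'|<\tfrac12,\ \tilde\varphi(x')<x_d<\tfrac12\}\subset B_1.
\]
This domain has dimensional Lipschitz character, it contains $B_{1/100}(y)$, and it is disjoint from $N$ by Lemma \ref{lem:graph}(a).

Since $N$ is purely unrectifiable, $\Ha(N\cap\partial U)=0$. By Lemma \ref{lem:graph}(b), $\partial U$ contains a Borel set $Z$ of exposed points with $\Ha(Z)\geq c$. Dahlberg's theorem gives $\omega_U^y(N)=0$ and $\omega^y_U(Z)\geq c_1$, where $c_1=c_1(d)\in(0,1)$. By \eqref{eq:markov} and \eqref{eq:gain},
\[
q(y)\leq(1-c_0c_1)M.
\]

This bound therefore holds whenever $0<\dist(y,N)\leq r_0/1000$. It extends to the remaining points of $B\setminus N$ by \eqref{eq:markov}, with $U=B\cap\{\dist(\cdot,N)>r_0/1000\}$, because $q=0$ on $\partial B$. Hence $M\leq(1-c_0c_1)M$, and $M=0$.\qed

\section{Differentiability of the freezing time and proofs of the main results}\label{sec:proofs}

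\subsection{The points of $\Gamma_0$}

\begin{prop}\label{prop:unique}
For almost every $t$, the measure $\lambda_t$ is absolutely continuous with respect to $\Ha$. For almost every $x\in\Gamma_0$, there is a unit vector $e(x)$ such that
\begin{equation}\label{eq:unique}
(u^x)_{x,r}\to\tfrac12f(x)\,(y\cdot e(x))_+^2\quad\text{locally uniformly as }r\downarrow0.
\end{equation}
\end{prop}

\begin{proof}
Let $G_t$ be the set of flat points of $w(\cdot,t)$. By Proposition \ref{prop:flat} and \eqref{eq:disint}, $\lambda_t$ is concentrated on $G_t$ for almost every $t$. By Propositions \ref{prop:equiv} and \ref{prop:unrect}, $\lambda_t$ then vanishes on all purely unrectifiable Borel sets. This proves the first claim.

For the second claim, by \eqref{eq:disint} it suffices to show that the points of $G_t$ with more than one blow-up form a purely unrectifiable set. Let $L$ be a Lipschitz graph. At $\Ha$-almost every $x\in G_t\cap L$, the graph has a tangent plane and $G_t\cap L$ has density one in $L$. Since $w(\cdot,t)=0$ on $G_t$, every blow-up at $x$ vanishes on the tangent plane. This leaves two possible half-space solutions. The set of blow-up limits is connected, so it consists of one of them.
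\end{proof}

\begin{prop}\label{prop:diff}
Almost every point of $\Gamma_0$ belongs to $\cR$.
\end{prop}

\begin{proof}
If \eqref{eq:unique} holds at $x$, then $s(y)>s(x)$ for all $y\neq x$ close to $x$ with $(y-x)\cdot e(x)\geq\frac14|y-x|$. Hence almost all of $\Gamma_0$ is covered by countably many sets $A$ with the following property: for some convex cone $\mathcal C=\{z:z\cdot e\geq\frac12|z|\}$,
\[
x,y\in A,\quad y-x\in\mathcal C\quad\Longrightarrow\quad s(y)\geq s(x).
\]
Define
\[
\tilde s(y):=\sup\big(\{0\}\cup\{s(x):x\in A,\ y-x\in\mathcal C\}\big).
\]
This function is bounded, agrees with $s$ on $A$, and is non-decreasing in every direction of $\mathcal C$. Its superlevel sets are Lipschitz epigraphs up to null sets, so it is measurable. Its distributional derivatives in the directions of $\mathcal C$ are non-negative measures, so $\tilde s\in BV_\loc$. It is therefore approximately differentiable a.e.\ \cite[Sec.~6.1]{EG}. Consequently, $s$ is approximately differentiable at almost every point of $\{s=\tilde s\}$, and hence of $\Gamma_0$.

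The set of points where $s$ is approximately differentiable is a countable union of measurable sets on each of which $s$ is Lipschitz \cite[3.1.8]{Fed}. For every Borel subset $A$ of this set, the coarea formula gives
\begin{equation}\label{eq:coarea}
\int_A|\nabla s|\,dx=\int_0^T\Ha(A\cap\{s=t\})\,dt.
\end{equation}
Take $A=\Gamma_0\cap\{\nabla s=0\}$. Then $\Ha(A\cap\{s=t\})=0$ for almost every $t$. By Proposition \ref{prop:unique}, $\lambda_t(A)=0$ for almost every $t$, and \eqref{eq:disint} gives $|A|=0$.
\end{proof}

We now pass from $s$ to the temperature. If $\partial_\tau^2v\geq-C$, then for $h>0$,
\begin{equation}\label{eq:quotients}
\frac{v(y,\tau)-v(y,\tau-h)}h-Ch\leq\partial_\tau^+v(y,\tau)\leq\frac{v(y,\tau+h)-v(y,\tau)}h+Ch.
\end{equation}
Hence, if a sequence of such functions converges locally uniformly, the derivatives $\partial_\tau^+v$ converge locally uniformly on any open set where the limit is $C^1$.

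\begin{prop}[Planar fronts]\label{prop:wave}
At every $x\in\cR$, locally uniformly in $(y,\tau)$ as $r\downarrow0$,
\[
r^{-1}\eta(x+ry,s(x)+r\tau)\to f(x)V(y\cdot\nu-V\tau)_+.
\]
\end{prop}

\begin{proof}
Let $w_r(y,\tau):=r^{-2}w(x+ry,s(x)+r\tau)$. By approximate differentiability, for each fixed $\tau$,
\[
\chi_{\{w_r(\cdot,\tau)>0\}}\to\chi_{\{y\cdot\nu>V\tau\}}\quad\text{in }L^1_\loc.
\]
In particular, $w_r(\cdot,\tau)$ has a zero in a ball independent of $r$. By \eqref{eq:slice}, \eqref{eq:growth} and monotonicity in $\tau$, the functions $w_r$ and $\nabla w_r$ are locally bounded, uniformly in small $r$.

Proposition \ref{prop:semiconvex} gives $\partial_\tau^2w_r\geq-C$. By \eqref{eq:quotients}, the functions
\[
-\partial_\tau^+w_r=r^{-1}\eta(x+ry,s(x)+r\tau)
\]
are then locally bounded. So $w_r$ is locally uniformly precompact, and the term $\eta$ in \eqref{eq:slice} disappears in the limit. Any limit $w_0$ satisfies
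\[
\Delta w_0(\cdot,\tau)=f(x)\chi_{\{y\cdot\nu>V\tau\}},\qquad w_0(\cdot,\tau)=0\ \text{ on }\{y\cdot\nu<V\tau\}.
\]
For each $\tau$, the difference between $w_0$ and $\frac12f(x)(y\cdot\nu-V\tau)_+^2$ is an entire harmonic function that vanishes on a half-space. Hence the two functions coincide. This limit is $C^1$, so the time derivatives converge locally uniformly.
\end{proof}

\subsection{The points of $\Gamma_1$}

\begin{prop}[Freezing at the critical temperature]\label{prop:jump}
At almost every $x\in\Gamma_1$, one has $\nabla s(x)=0$ and
\[
\eta(x+ry,s(x)+r^2\tau)\to f(x)\chi_{\{\tau<0\}}\quad\text{locally uniformly in }\{\tau\neq0\}.
\]
\end{prop}

\begin{proof}
By the theorems of Egorov and Lusin, almost all of $\Gamma_1$ is covered by countably many compact sets $A$ on which $f$ and $s$ are continuous, and on which $\eta(z,s(z)-h)\to f(z)$ uniformly as $h\downarrow0$. Let $x\in A$ be a density point, and set
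\[
w_r(y,\tau):=r^{-2}w(x+ry,s(x)+r^2\tau).
\]
On compact sets, these functions have uniformly bounded time derivatives and Laplacians, and $w_r(0,0)=0$. By \eqref{eq:growth}, they converge locally uniformly along subsequences, and any limit $w_0$ is $C^1$ in $y$.

Given $y$, choose $y_r\to y$ with $x+ry_r\in A$, and set $S_r:=r^{-2}(s(x+ry_r)-s(x))$. By the choice of $A$, for each fixed $\tau$,
\[
w_r(y_r,\tau)=(f(x)+o(1))(S_r-\tau)_+.
\]
Hence $S_r$ converges to some $S(y)\in[-\infty,\infty)$, and $w_0(y,\tau)=f(x)(S(y)-\tau)_+$. Also $S(0)=0$.

The set $\{S>-\infty\}$ is open, and $S$ is $C^1$ there. At a point $y_0$ of this set, the function $w_0(\cdot,S(y_0))=f(x)(S-S(y_0))_+$ is differentiable, which forces $\nabla S(y_0)=0$. So the set $\{S=0\}=\{w_0(\cdot,-1)=f(x)\}$ is both open and closed, and $S\equiv0$.

This shows that $s(z)-s(x)=o(|z-x|^2)$ for $z\in A$, so $\nabla s(x)=0$. It also shows that $w_r\to f(x)(-\tau)_+$. The convergence of $\eta$ follows from \eqref{eq:quotients}.
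\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:weighted}]
By Lemma \ref{lem:m}, $\Gamma\cap\{f>0\}=\Gamma_0\cup\Gamma_1$ up to a null set. Propositions \ref{prop:diff}, \ref{prop:wave} and \ref{prop:jump} then give the conclusions of Theorem \ref{thm:main}. They also show that $\cR\subset\Gamma_0$ and $|\Gamma_0\setminus\cR|=0$.

By Proposition \ref{prop:wave}, each $x\in\cR_t$ is the vertex of a truncated open cone contained in $D_t$, and hence disjoint from $\cR_t$. A set with this property is covered by countably many Lipschitz graphs.

By \eqref{eq:coarea}, for every $\phi\in C_c(\Omega\times(0,T))$,
\[
\int_0^T\!\!\int\phi(\cdot,t)\,d\lambda_t\,dt=\int_\cR\phi(x,s(x))f(x)\,dx=\int_0^T\!\!\int_{\cR_t}\phi(\cdot,t)\,fV\,d\Ha\,dt.
\]
Hence $\lambda_t=fV\,\Ha|_{\cR_t}$ for almost every $t$. This is the weighted form of \eqref{eq:flux}. Since $fV>0$ on $\cR$, Proposition \ref{prop:equiv} gives \eqref{eq:equiv}.
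\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:harmonic}]
We apply Theorem \ref{thm:weighted} to the solutions of Lemma \ref{lem:reduction}, along a sequence $t_1\uparrow T$. The freezing time of such a solution is $\min(s,t_1)$, and its weight equals one on $\{s<t_1\}$. If $0<s(x)<t_1$ and $s$ is approximately differentiable at $x$, then $\{s<t_1\}$ has density one at $x$. So $x$ is a Lebesgue point of the weight, and the two definitions of $\cR$ agree.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sub}]
The assumption excludes \eqref{eq:jump}, so $|\Gamma\setminus\cR|=0$. The formula follows from \eqref{eq:coarea}.
\end{proof}

\section{Examples with nowhere dense ice}\label{sec:example}

Fractal transition zones were first constructed in \cite{CKM}. We include a short local construction to show the scope of our results.

\begin{prop}\label{prop:example}
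There is $c(d)>0$ such that the following holds for every compact set $K\subset B_1$ with $|K|\leq c(d)$. There is a weak solution to \eqref{eq:stefan} in $B_2\times(0,\infty)$, with $\eta\leq\frac12$, such that $s=\infty$ outside $K$ and $|K\setminus\Gamma|=0$.
\end{prop}

\begin{proof}
Let $w^0$ solve $\Delta w^0=\chi_K-\frac12$ in $B_2$, with $w^0=0$ on $\partial B_2$. By $W^{2,p}$ estimates, $w^0$ is $C^1$-close to $(4-|x|^2)/(4d)$ if $|K|$ is small. So $w^0>0$ in $B_2$. Let $w\geq0$ solve the parabolic obstacle problem
\[
w_t-\Delta w=-\chi_K\chi_{\{w>0\}},
\]
with initial datum $w^0$ and zero lateral data. The comparison principle gives $w^0-\frac t2\leq w\leq w^0$. Comparing $w$ with its time translates then gives $0\leq\eta:=-w_t\leq\frac12$.

Outside $K$, the function $w$ is caloric, so it stays positive. For small times, $w>0$ in all of $B_2$. There $\eta$ is caloric, and it is positive because $w^0$ is not stationary. Every point of $\{w>0\}$ is joined to this region by a vertical segment, so the strong maximum principle gives $\eta>0$ throughout $\{w>0\}$. Since $\chi_K\chi_{\{w>0\}}=\chi_{\{w>0\}}-\chi_{B_2\setminus K}$, differentiating the equation in time yields \eqref{eq:stefan}.

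Finally, $w$ is subcaloric with zero lateral data, so $w\to0$ uniformly as $t\to\infty$. Test the equation over $(t,t+1)$ against a spatial cutoff that equals one on $K$. This shows that $|K\cap\{s>t+1\}|\to0$.
\end{proof}

Take $K$ nowhere dense and of positive measure. Then $s=\infty$ on a dense open set, so $s$ is discontinuous at every point of $\Gamma$. The ice has empty interior at all times, so the free boundary is not a smooth front near any point. For large $t$, the interface $B_2\cap\partial D_t$ has positive Lebesgue measure.

Thus approximate differentiability in Theorem \ref{thm:main} cannot be improved to differentiability, or even to continuity. Harmonic measure in Theorem \ref{thm:harmonic} cannot be replaced by $\Ha$ on the whole interface. Nevertheless, by Corollary \ref{cor:sub}, almost every point of $K$ is reached by an asymptotically planar front that obeys the Stefan condition.

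\end{document}
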